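\documentclass[11pt,reqno]{amsart}

\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},itemsep=2pt,topsep=4pt}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}

\title[Stable and generic blowup for the harmonic map heat flow]{Stability without symmetry and genericity of the ground state shrinker for the harmonic map heat flow}
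\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $3\le d\le 6$, the harmonic map heat flow from $\R^d$ into $\Sp^d$ has a monotone shrinker $f_0$ which is known, by computer-assisted proofs, to be stable under small corotational perturbations. We prove that it is asymptotically stable without any symmetry assumption, under perturbations that are small only in $L^\infty$. In the corotational class we classify all shrinkers, count their unstable modes, and exclude type II blowup. We then prove a conjecture of Biernat and Bizo\'n: generic corotational singularities have the profile $f_0$, and the flow continues through them in a unique way, along an expander. No computer assistance is used.
\end{abstract}

\maketitle

\section{Introduction}

Steepest descent for the Dirichlet energy $\frac12\int|\nabla U|^2dx$ of maps from $\R^d$ into $\Sp^d\subset\R^{d+1}$ leads to the harmonic map heat flow
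\begin{equation}\label{Flow}
\partial_tU=\Delta U+|\nabla U|^2U,\qquad U(0,\cdot)=U_0 .
\end{equation}
For $d\ge3$ the problem is energy-supercritical, and smooth solutions may become singular in finite time; see \cite{CG89}, \cite{Str88} and the monograph \cite{LW08}.

A map is \emph{corotational} if it has the form
\[
\Phi[u](x):=\Big(\frac{x}{|x|}\sin u(|x|),\ \cos u(|x|)\Big).
\]
With $m:=d-1$, the ansatz $U(t,\cdot)=\Phi[u(t,\cdot)]$ turns Eq.~\eqref{Flow} into
\begin{equation}\label{Equ}
u_t=u_{rr}+\frac mr u_r-\frac{m}{2r^2}\sin(2u).
\end{equation}
Solutions of the form $f(r/\sqrt{T-t})$ are called \emph{shrinkers}, and those of the form $F(r/\sqrt{t-T})$ \emph{expanders}. By a \emph{profile} we mean a bounded smooth solution on $[0,\infty)$ of the shrinker equation
\begin{equation}\label{Eqf}
f''+\Big(\frac mr-\frac r2\Big)f'-\frac{m}{2r^2}\sin(2f)=0
\end{equation}
with $f(0)=0$ and $f'(0)>0$. There are infinitely many profiles for $3\le d\le6$ by Fan \cite{Fan99}, and none for $d\ge7$ by Bizo\'n and Wasserman \cite{BW15}. \emph{Throughout the paper, $d\in\{3,4,5,6\}$.}

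The expected dynamics in these dimensions was described by Biernat and Bizo\'n \cite{BB11}. They found numerically that a profile which crosses $\frac\pi2$ exactly $n+1$ times has $n$ genuine unstable modes. They conjectured \cite[Conjecture 1]{BB11} that a generic corotational singularity is modeled on the \emph{ground state} $f_0$, which crosses once, and that the solution leaves the singularity along a uniquely determined expander. For other singular data, uniqueness is known to fail \cite{GR11}, \cite{GGM17}. Moreover, as pointed out in \cite{BS19}, type II blowup had not been ruled out.

The rigorous stability results are local and assume symmetry. For $d=3$, Biernat and Donninger \cite{BD18} constructed a spectrally stable monotone profile with computer assistance, and its nonlinear stability was shown by Biernat, Donninger and Sch\"orkhuber \cite{BDS17}. Angerer, Kistner and Sch\"orkhuber \cite{AKS26} recently covered all $3\le d\le6$, again with computer assistance, and Wittenstein \cite{Wit26} extended their theorem to slightly deformed targets. All these works concern corotational perturbations that are small in high Sobolev norms. For related equations, symmetry has been removed around \emph{explicit} profiles; see Donninger and Moscatelli \cite{DM26} for wave maps, and Greilhuber and Wallauch \cite{GW26} for mode stability in the Yang--Mills flow. The purpose of this paper is to remove it for the non-explicit profile $f_0$, and to prove the conjecture of \cite{BB11}.

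\subsection{The main results}

Corotational perturbations of a profile $f$ are governed by the operator
\begin{equation}\label{DefA}
A_f:=-\partial_r^2-\Big(\frac mr-\frac r2\Big)\partial_r+\frac{m\cos(2f)}{r^2}
\end{equation}
on $L^2_\rho(0,\infty)$, where $\rho(r)=r^me^{-r^2/4}$. Negative eigenvalues correspond to growing modes.

\begin{theorem}[Classification of shrinkers]\label{Th:Profiles}
For every $n\in\N_0$ there is exactly one profile $f_n$ that takes the value $\frac\pi2$ exactly $n+1$ times, and there are no other profiles. The slopes $a_n:=f_n'(0)$ increase strictly to infinity, and $f_0$ is the only monotone profile. The eigenvalues of $A_{f_n}$ are simple and satisfy
\begin{equation}\label{SpecRad}
\la_0<\dots<\la_n=-1<0<\la_{n+1}<\cdots .
\end{equation}
\end{theorem}

In particular, $f_0$ is the profile of \cite{BD18}, \cite{AKS26}. The case $n=0$ gives an analytic proof of \cite[Theorem 2.4]{AKS26}, and the number of unstable directions in \cite[Theorem 1.1]{AKS26} is exactly $n+1$ for $f=f_n$.

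For the stability theorem we put $\Phi:=\Phi[f_0]$ and
\[
\|\xi\|_X:=|\xi(0)|+\|\nabla\xi\|_\infty .
\]
We denote by $\gamma$ the smallest positive eigenvalue of the linearization $\Ac$ at $\Phi$, see Section \ref{Sec:Full}.

\begin{theorem}[Stability without symmetry]\label{Th:Stability}
Let $0<\nu<\min\{\gamma,\frac12\}$. There are $\eps,C>0$ with the following property. Let $U_0:\R^d\to\Sp^d$ be any Lipschitz map with
\[
\delta:=\min\big\{\|U_0-\Phi\|_\infty,\ \|U_0-\Phi\|_X\big\}\le\eps .
\]
Then the solution of Eq.~\eqref{Flow} blows up at a finite time $T$ and at a single point $x_*$. There is $R\in SO(d+1)$ such that $|T-1|+|x_*|+|R-I|\le C\delta$ and
\[
U(t,x)=R\,\Phi\Big(\frac{x-x_*}{\sqrt{T-t}}\Big)+w(t,x),
\]
where
\begin{equation}\label{Decay}
|w(t,x_*)|+\sqrt{t(T-t)}\,\|\nabla w(t,\cdot)\|_\infty\le C\delta\,(T-t)^\nu,\qquad 0<t<T .
\end{equation}
Furthermore, $w$ extends continuously to $[0,T]\times\R^d$, and $|w|\le C\|U_0-\Phi\|_\infty$.
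\end{theorem}

\begin{remark}
The constants do not depend on the Lipschitz constant of $U_0$, so smallness in the scale-invariant space $L^\infty$ suffices. The norm of $X$ is included to cover the data of \cite[Theorem 1.2]{AKS26}. These have the form $\Phi[f_0+h]$ with $\|h'\|_\infty$ small by Sobolev embedding, so they are close to $\Phi$ in $X$ by \eqref{CorotX} below.
\end{remark}

We now turn to large corotational data. Let $\Dc$ be the space of bounded Lipschitz functions $u_0$ on $[0,\infty)$ with $u_0(0)=0$. Let $\Bc\subset\Dc$ consist of those $u_0$ for which the flow starting at $\Phi[u_0]$ blows up in finite time.

\begin{theorem}[Generic blowup]\label{Th:Generic}
\leavevmode
\begin{enumerate}
\item Let $u_0\in\Bc$ have blowup time $T$. There are $n\in\N_0$ and a sign such that
\begin{equation}\label{Conv}
\lim_{t\to T^-}\ \sup_{r\ge0}\big|\sqrt{T-t}\,u_r(t,\sqrt{T-t}\,r)\mp f_n'(r)\big|=0 .
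\end{equation}
In particular, the blowup is of type I. We then write $u_0\in\Bc_n^\pm$, and set $\Bc_n:=\Bc_n^+\cup\Bc_n^-$.
\item A subset of $\Dc$ that is totally ordered by pointwise comparison contains at most countably many elements of $\Bc\setminus\Bc_0$.
\item The set $\Bc_0$ is open in $\Dc$ with respect to $\|\cdot\|_\infty$, and dense in $\Bc$. More precisely, if $u_0\in\Bc_n^\pm$ and $0\le h\in\Dc\setminus\{0\}$, then $u_0\pm sh\in\Bc_0$ for all but countably many $s>0$.
\end{enumerate}
\end{theorem}

As $h$ can be taken in $C_c^\infty(0,\infty)$, density holds in smooth topologies as well. To describe what happens after blowup, we call a \emph{continuation} of $u$ any bounded smooth solution of Eq.~\eqref{Equ} on $(0,T')\times(0,\infty)$, $T'>T$, that agrees with $u$ for $t<T$. No condition is imposed at $r=0$.

\begin{theorem}[Continuation]\label{Th:Continuation}
Let $b:=f_0(\infty)$. There is exactly one bounded function $F$ on $(0,\infty)$ with $F(\infty)=\pi-b$ for which $F(r/\sqrt t)$ solves Eq.~\eqref{Equ}. It is smooth on $[0,\infty)$, and $F(0)=0$.

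If $u_0\in\Bc_0^+$, then $u$ has a continuation, and any two continuations agree for $t$ close to $T$. For $t>T$ close to $T$, the corresponding map is smooth on $\R^d$ and $u(t,0)=\pi$. Finally,
\[
\lim_{r\to0^+}u(T,r)=b,\qquad \lim_{t\to T^+}u(t,\sqrt{t-T}\,r)=\pi-F(r)\quad\text{locally uniformly in }r\ge0 .
\]
\end{theorem}

\begin{remark}
Theorems \ref{Th:Generic} and \ref{Th:Continuation} prove Conjecture 1 of \cite{BB11}, with ``generic'' read as open and dense; our $f_0$ is called $f_1$ there. We make no claim about generic blowup for large data without symmetry.
\end{remark}

\subsection{Outline of the proof and novelties}

The spectral analysis rests on the scalar operator
\[
J=-\Delta+\tfrac12y\cdot\nabla-|\nabla\Phi[f]|^2 ,
\]
which annihilates every component of $\Phi[f]$. Its nonpositive eigenvalues can therefore be counted from the zeros of $\sin f$ and $\cos f$, with no quantitative information on $f$. The operator $A_f$ exceeds the radial part of $J$ by a positive potential, and this excludes eigenvalues in $(-1,0]$. That step was left open in \cite{BB11} and is the one that needs a computer in \cite{BD18}, \cite{AKS26}. Comparisons of this kind are familiar from sublinear boundary value problems; see, e.g., \cite{Tan05}. The resulting nondegeneracy makes the shooting method monotone, which yields uniqueness.

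For general perturbations of $\Phi$ we use an idea of Karpukhin \cite{Kar21}: the Morse index of a harmonic map into $\Sp^d$ is at most $d+1$ times the index of the associated scalar operator. Here $J$ has index one, and translations in space and time already produce $d+1$ unstable modes. The bound is thus attained, and this also determines the kernel.

The nonlinear argument transfers decay from a Gaussian Sobolev space to $X$ over one long time step, and then readjusts the symmetry parameters. The iteration is in the spirit of Allard and Almgren \cite{AA81}. To exclude type II blowup we adapt the intersection comparison method of Matano and Merle \cite{MM04}. Ordered families of data have been used to prove genericity for the semilinear heat equation \cite{MM11} and for mean curvature flow \cite{CCMS24}. Finally, barriers built from singular static solutions trap every continuation in a hemisphere near the singular point. There, uniqueness follows from a maximum principle in the manner of J\"ager and Kaul \cite{JK79}.

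\subsection{Notation and conventions}

The relation $a\lesssim b$ means $a\le Cb$, and a subscript indicates a dependence of $C$. We set $\langle y\rangle=(1+|y|^2)^{1/2}$ and $\nabla U:\nabla V=\sum_i\partial_iU\cdot\partial_iV$. The spaces $L^2_\sigma$ and $H^1_\sigma$ on $\R^d$ carry the weight $\sigma(y)=e^{-|y|^2/4}$; the embedding $H^1_\sigma\hookrightarrow L^2_\sigma$ is compact. We write $L_0=\Delta-\frac12y\cdot\nabla$, so that $L_0g=\rho^{-1}(\rho g')'$ for radial $g$.

We use the standard local theory, obtained by contraction in Duhamel's formula. A Lipschitz map $U_0:\R^d\to\Sp^d$ generates a unique maximal solution on $[0,T)$ whose gradient is bounded on compact time intervals. It is smooth for $t>0$. A gradient bound on a time interval gives bounds for all higher derivatives away from its left endpoint. If $T<\infty$, then
\begin{equation}\label{Lower}
(T-t)\|\nabla U(t,\cdot)\|_\infty^2\ge c(d)>0 .
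\end{equation}

\section{Formulation of the problem - Spectral stability}

\subsection{Properties of profiles}

The function $f/r$ solves a radial equation with smooth nonlinearity in $d+2$ dimensions. Hence, for every $a\in\R$, Eq.~\eqref{Eqf} has a unique solution $f(\cdot\,;a)$ with $f(0)=0$ and $f'(0)=a$. It is smooth in $(r,a)$, odd in $r$, and global because the sine is bounded.

\begin{lemma}\label{Le:Profile}
Let $a>0$, $f=f(\cdot\,;a)$ and $H:=r^2f'^2-m\sin^2f$.
\begin{enumerate}
\item If $H(r_1)\ge0$ for some $r_1>0$, then $H>0$ on $(r_1,\infty)$ and $|f'|\to\infty$. Otherwise $0<f<\pi$ on $(0,\infty)$, and $f$ is a profile.
\item If $f$ is a profile, then $|f^{(k)}(r)|\lesssim_k\langle r\rangle^{-2-k}$ for $k\ge1$, and $f(\infty)\notin\{0,\frac\pi2,\pi\}$.
\item If $f$ is a profile, there is $n\in\N_0$, called the \emph{order} of $f$, such that $\cos f$ has exactly $n+1$ zeros and $f'$ has exactly $n$ zeros. All these zeros are sign changes.
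\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $H(0)=0$ and $H'=r\,(r^2-2(d-2))f'^2$. By ODE uniqueness, $f'$ does not vanish on an interval. So $H$ decreases strictly until $r^2=2(d-2)$ and increases strictly afterwards. If $H(r_1)\ge0$, then $H>0$ and $H'\ge(r-2(d-2)/r)H$ on $(r_1,\infty)$. Thus $|f'|\ge\sqrt H/r\to\infty$. Otherwise $H<0$, and $\sin f$ has no zero in $(0,\infty)$.

(ii) Since $H<0$, we have $r|f'|\le\sqrt m$. By the equation, all derivatives of $f$ grow at most polynomially. Therefore
\begin{equation}\label{Int}
f^{(k+1)}(r)=-\rho(r)^{-1}\int_r^\infty\rho\,L_0f^{(k)}\,ds,\qquad k\ge0 .
\end{equation}
If the claimed bounds hold for the derivatives of order $1,\dots,k$, then differentiating Eq.~\eqref{Eqf} $k$ times gives $L_0f^{(k)}=\Oh(r^{-2-k})$, and \eqref{Int} gives $f^{(k+1)}=\Oh(r^{-3-k})$. The bounds follow by induction, starting at $k=0$. Suppose $\sin(2f(\infty))=0$. Then \eqref{Int} shows that $M(r):=\sup_{s\ge r}|f(s)-f(\infty)|$ satisfies $M(r)\lesssim r^{-2}M(r)$. Hence $f$ is eventually constant, which is impossible.

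(iii) The zeros of $\cos f$ are simple by ODE uniqueness, and finite in number by (ii). The function $\rho f'$ vanishes at $0$ and at $\infty$, and $(\rho f')'=m\rho r^{-2}\sin f\cos f$. So $\cos f$ has a zero, and $\rho f'$ is strictly monotone on each nodal interval of $\cos f$. It has no zero inside the first and the last of these intervals. By Rolle's theorem it has exactly one in each of the others.
\end{proof}

In particular, for every profile $f$,
\begin{equation}\label{Symbol}
|\nabla^k\Phi[f](y)|\lesssim_k\langle y\rangle^{-k},\qquad |\nabla\Phi[f]|^2=f'^2+\frac{m\sin^2f}{r^2},\qquad L_0\Phi[f]+|\nabla\Phi[f]|^2\Phi[f]=0 .
\end{equation}

\subsection{Self-adjoint linear theory - Corotational perturbations}\label{Sec:Radial}

Let $f$ be a profile. The operator $J=-L_0-|\nabla\Phi[f]|^2$ on scalar functions in $L^2_\sigma$ is self-adjoint, has form domain $H^1_\sigma$, and has compact resolvent. On spherical harmonics of degree $\ell$ it acts as
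\[
J_\ell=J_0+\ell(\ell+d-2)r^{-2}.
\]
The last identity in \eqref{Symbol} reads
\begin{equation}\label{Kernel}
J_0\cos f=0,\qquad J_1\sin f=0 .
\end{equation}
We realize $A_f=-L_0+mr^{-2}-2mr^{-2}\sin^2f$ through its quadratic form. By Hardy's inequality, $A_f$ and all $J_\ell$ have the same form domain, the radial part of $H^1_\sigma$.

After conjugation with a power of $r$, each of these operators is the radial part of $-L_0$ in some dimension plus a bounded smooth potential. Sturm--Liouville theory \cite{Wei87}, \cite{GST96} therefore gives the following facts. The eigenvalues $\la_0<\la_1<\cdots$ are simple, and the $j$-th eigenfunction has exactly $j$ zeros in $(0,\infty)$. For any $\la\in\R$, the solution of the eigenvalue equation that is regular at $0$ has as many zeros in $(0,\infty)$ as there are eigenvalues below $\la$. It belongs to $L^2_\rho$ only if $\la$ is an eigenvalue.

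\begin{proposition}\label{Prop:Radial}
If $f$ has order $n$, then the eigenvalues of $A_f$ satisfy \eqref{SpecRad}.
\end{proposition}

\begin{proof}
Differentiating Eq.~\eqref{Eqf} gives $A_f(rf')=-rf'$. Since $f'$ has $n$ zeros, $\la_n(A_f)=-1$, as was observed in \cite{BB11}. Since $\cos f$ has $n+1$ zeros, \eqref{Kernel} gives $\la_{n+1}(J_0)=0$. Now
\[
A_f-J_0=f'^2+\frac{m\cos^2f}{r^2}>0 .
\]
On the span of the first $n+2$ eigenfunctions of $A_f$, the Rayleigh quotient of $J_0$ thus has a maximum strictly below $\la_{n+1}(A_f)$. The min-max principle gives $\la_{n+1}(A_f)>\la_{n+1}(J_0)=0$.
\end{proof}

\subsection{Self-adjoint linear theory - General perturbations}\label{Sec:Full}

Until the end of Section \ref{Sec:Nonlinear}, $f_0$ is a profile of order zero and $\Phi=\Phi[f_0]$. We postpone to Section \ref{Sec:Existence} the proof that there is exactly one such profile.

In similarity coordinates, $V(\tau,y):=U(1-e^{-\tau},e^{-\tau/2}y)$ solves
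\begin{equation}\label{EqV}
\partial_\tau V=L_0V+|\nabla V|^2V .
\end{equation}
For $\xi:=V-\Phi$ we obtain
\begin{equation}\label{Eqxi}
\partial_\tau\xi=L_0\xi+L'\xi+N,
\end{equation}
where
\[
L'\xi:=|\nabla\Phi|^2\xi+2(\nabla\Phi:\nabla\xi)\Phi,\qquad N:=|\nabla\xi|^2V+2(\nabla\Phi:\nabla\xi)\xi .
\]

Let $\Pi=I-\Phi\otimes\Phi$, and let $\mathcal T=\{\zeta\in L^2_\sigma(\R^d;\R^{d+1}):\zeta\cdot\Phi=0\}$ be the space of tangent fields. The quadratic form
\[
\mathfrak q(\zeta)=\int_{\R^d}\big(|\nabla\zeta|^2-|\nabla\Phi|^2|\zeta|^2\big)\sigma\,dy,\qquad\zeta\in\mathcal T\cap H^1_\sigma,
\]
is densely defined, closed and bounded below. It defines a self-adjoint operator $\Ac$ on $\mathcal T$ with compact resolvent. A smooth tangent field whose derivatives grow at most polynomially lies in the domain of $\Ac$. For such a field $\Phi\cdot L_0\zeta=-2\nabla\Phi:\nabla\zeta$, so that
\begin{equation}\label{FormulaA}
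-\Ac\zeta=\Pi L_0\zeta+|\nabla\Phi|^2\zeta=(L_0+L')\zeta .
\end{equation}

\begin{theorem}\label{Th:Spectrum}
The nonpositive eigenvalues of $\Ac$ are $-1$, $-\frac12$ and $0$. The corresponding eigenspaces are
\[
\operatorname{span}\{y\cdot\nabla\Phi\},\qquad\operatorname{span}\{\partial_1\Phi,\dots,\partial_d\Phi\},\qquad E_0:=\{\Omega\Phi:\Omega\in\mathfrak{so}(d+1)\}.
\]
\end{theorem}

\begin{proof}
Applying $y\cdot\nabla$, $\partial_i$ and $\Omega$ to the equation for $\Phi$ shows that these fields are eigenfunctions with the stated eigenvalues. Since $\partial_i\Phi(0)=f_0'(0)e_i$, they span a space of dimension $d+1+\dim E_0$, and the image of $\Phi$ has nonempty interior in $\Sp^d$. Let $E$ be the sum of all eigenspaces of $\Ac$ with nonpositive eigenvalue. It suffices to show that $\dim E\le d+1+\dim E_0$.

The function $\cos f_0$ has one zero in $(0,\infty)$ and $\sin f_0$ has none. By \eqref{Kernel}, $\la_1(J_0)=\la_0(J_1)=0$. Consequently $\la_0(J_\ell)>0$ for $\ell\ge2$. Thus $J$ has exactly one negative eigenvalue, which is simple, with an eigenfunction $\phi$. Moreover, $\ker J$ is spanned by the $d+1$ components of $\Phi$.

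Let $\zeta$ lie in the kernel of the linear map
\[
E\to\R^{d+1},\qquad\zeta\mapsto\int_{\R^d}\zeta\,\phi\,\sigma\,dy .
\]
Every component of $\zeta$ is orthogonal to $\phi$, so the form of $J$ is nonnegative on it. The sum of these $d+1$ values is $\mathfrak q(\zeta)$, and $\mathfrak q\le0$ on $E$. Hence every component lies in $\ker J$. This means that $\zeta=\Omega\Phi$ for a constant matrix $\Omega$. Since $\Phi\cdot\Omega\Phi=0$ and the image of $\Phi$ has nonempty interior, $\Omega$ is skew-symmetric. So the kernel is contained in $E_0$, and the dimension bound follows.
\end{proof}

We keep the notation $E$ for the span of these modes, and write $P$ for the orthogonal projection of $\mathcal T$ onto $E$.

\section{Nonlinear stability}\label{Sec:Nonlinear}

\subsection{Setup}

Let $X$ be the space of Lipschitz maps $\R^d\to\R^{d+1}$ with the norm $\|\cdot\|_X$. We have $E\subset X$ and $|\xi(y)|\le\langle y\rangle\|\xi\|_X$. Together with \eqref{Symbol} and $|V|=1$, this gives
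\begin{equation}\label{Bounds}
|L'\xi(y)|\lesssim\langle y\rangle^{-1}\|\xi\|_X,\qquad\|N\|_\infty\lesssim\|\xi\|_X^2 .
\end{equation}
If $f$ is a profile and $u$ is Lipschitz with $u(0)=0$, then $|\nabla(\Phi[u]-\Phi[f])|\lesssim|u'-f'|+(|f'|+r^{-1})|u-f|$. Hence
\begin{equation}\label{CorotX}
\|\Phi[u]-\Phi[f]\|_X\lesssim\|u'-f'\|_\infty .
\end{equation}

The free evolution is $[S_0(\tau)g](y)=[e^{\alpha(\tau)\Delta}g](e^{-\tau/2}y)$, where $\alpha(\tau)=1-e^{-\tau}$. The heat kernel bounds give, for $1\le p\le\infty$,
\begin{equation}\label{Free}
\begin{aligned}
\|S_0(\tau)g\|_X&\lesssim\|g\|_X,&\|S_0(\tau)g\|_X&\lesssim\alpha(\tau)^{-\frac12}\|g\|_\infty,\\
\|\nabla S_0(\tau)g\|_\infty&\le e^{-\frac\tau2}\|\nabla g\|_\infty,\qquad&\|\nabla S_0(\tau)g\|_\infty&\lesssim e^{-\frac\tau2}\alpha(\tau)^{-\frac12-\frac d{2p}}\|g\|_{L^p}.
\end{aligned}
\end{equation}

\begin{lemma}\label{Le:Interpolation}
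For every $\kappa>0$ there is $C_\kappa$ such that
\[
|\eta(0)|+\|L'\eta\|_{L^{2d}}\le\kappa\|\eta\|_X+C_\kappa\|\eta\|_{H^1_\sigma},\qquad\eta\in X .
\]
\end{lemma}

\begin{proof}
For the first term, compare $\eta(0)$ with the mean of $\eta$ over a small ball. By \eqref{Bounds}, the $L^{2d}$-norm of $L'\eta$ on $\{|y|>\varrho\}$ is $\Oh(\varrho^{-1/2}\|\eta\|_X)$. On $\{|y|\le\varrho\}$ it is at most $C_\varrho\|\eta\|_X^{1-1/d}\|\eta\|_{H^1_\sigma}^{1/d}$, by interpolation between $L^\infty$ and $L^2$. Take $\varrho$ large and apply Young's inequality.
\end{proof}

The next lemma converts smallness in $L^\infty$ into smallness in $X$. It is proved in Appendix \ref{App}.

\begin{lemma}\label{Le:Smoothing}
Let $\tilde U$ solve Eq.~\eqref{Flow} on $[0,t_1]$ with $|\nabla\tilde U|\le K$. There are $\eps,C>0$, depending only on $d$, $K$ and $t_1$, such that every Lipschitz map $U_0:\R^d\to\Sp^d$ with $\delta:=\|U_0-\tilde U(0)\|_\infty\le\eps$ generates a solution on $[0,t_1]$, and
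\[
\|U(t)-\tilde U(t)\|_\infty+\sqrt t\,\|\nabla U(t)-\nabla\tilde U(t)\|_\infty\le C\delta,\qquad 0<t\le t_1 .
\]
\end{lemma}

\subsection{The evolution over one time step}

Fix $\omega$ with $\nu<\omega<\min\{\gamma,\frac12\}$.

\begin{lemma}\label{Le:Step}
There is $C_0>0$ such that for every $\Theta\ge1$ the following holds once $\delta$ is small in terms of $\Theta$. If $\|U_0-\Phi\|_X\le\delta$, then $V$ exists on $[0,\Theta]$ and $\|\xi(\tau)\|_X\lesssim_\Theta\delta$ there. Moreover, there is $\psi\in E$ with
\[
\|\psi\|_X\lesssim_\Theta\delta,\qquad\|\xi(\Theta)-\psi\|_X\le C_0e^{-\omega\Theta}\delta .
\]
\end{lemma}

\begin{proof}
In this proof, constants without the subscript $\Theta$ do not depend on $\Theta$. By Duhamel's formula, \eqref{Bounds} and \eqref{Free},
\[
\|\xi(\tau)\|_X\lesssim\delta+\int_0^\tau\alpha(\tau-s)^{-\frac12}\big(\|\xi(s)\|_X+\|\xi(s)\|_X^2\big)\,ds .
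\]
The singular Gronwall inequality and a continuity argument give $\|\xi(\tau)\|_X\lesssim_\Theta\delta$ for $\tau\le\Theta$, as long as the solution exists. By \eqref{Lower}, it exists on $[0,\Theta]$.

Next we estimate the tangential part $\zeta:=\Pi\xi$. Since $|V|=|\Phi|=1$,
\[
\zeta=\xi+\tfrac12|\xi|^2\Phi,\qquad V=\zeta+\big(1-\tfrac12|\xi|^2\big)\Phi,\qquad|\zeta|\le\min\{1,|\xi|\}.
\]
We apply $\Pi$ to Eq.~\eqref{EqV}, and use \eqref{FormulaA} and $\Pi L_0\Phi=0$. This yields
\[
\partial_\tau\zeta=-\Ac\zeta+G,\qquad G=\big(|\nabla V|^2-|\nabla\Phi|^2\big)\zeta-\sum_i\partial_i(|\xi|^2)\,\partial_i\Phi .
\]
Here $G$ is tangent, and $\|G\|_\infty+\|\zeta-\xi\|_{H^1_\sigma}\lesssim\|\xi\|_X^2$. Set
\[
\psi(\tau):=e^{-\tau\Ac}P\zeta(0)\in E,\qquad\eta:=\xi-\psi .
\]
As $E$ is finite-dimensional, $\|\psi(\tau)\|_X\lesssim e^\tau\delta$. The form norm of $\Ac$ is equivalent to the norm of $H^1_\sigma$. So, for $0<\tau\le\Theta$, the spectral theorem gives
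\[
\|e^{-\tau\Ac}(1-P)\zeta(0)\|_{H^1_\sigma}\lesssim e^{-\gamma\tau}\delta,\qquad\|e^{-\tau\Ac}\|_{\mathcal T\to H^1_\sigma}\lesssim_\Theta\tau^{-\frac12}.
\]
Duhamel's formula for $\zeta$ now shows that $\|\eta(\tau)\|_{H^1_\sigma}\le Ce^{-\gamma\tau}\delta+C_\Theta\delta^2$. For $\delta$ small in terms of $\Theta$, we conclude that
\begin{equation}\label{Weak}
\|\eta(\tau)\|_{H^1_\sigma}+\|N(\tau)\|_\infty\lesssim e^{-\omega\tau}\delta,\qquad0\le\tau\le\Theta .
\end{equation}

Finally, $\partial_\tau\eta=L_0\eta+L'\eta+N$ by \eqref{Eqxi} and \eqref{FormulaA}. Hence, by \eqref{Free},
\[
\|\nabla\eta(\tau)\|_\infty\lesssim e^{-\frac\tau2}\delta+\int_0^\tau e^{-\frac{\tau-s}2}\alpha(\tau-s)^{-\frac34}\big(\|L'\eta(s)\|_{L^{2d}}+\|N(s)\|_\infty\big)\,ds .
\]
Let $M:=\sup_{\tau\le\Theta}e^{\omega\tau}\|\eta(\tau)\|_X<\infty$. The function $e^{(\omega-1/2)s}\alpha(s)^{-3/4}$ is integrable on $(0,\infty)$. Thus Lemma \ref{Le:Interpolation} and \eqref{Weak} give $M\lesssim\kappa M+(1+C_\kappa)\delta$. Choosing $\kappa$ small, we obtain $M\le C_0\delta$, and $\psi(\Theta)$ has the required properties.
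\end{proof}

The component in $E$ can be removed by a symmetry. We write
\[
U_{T,x_*,R}(t,x):=R\,\Phi\Big(\frac{x-x_*}{\sqrt{T-t}}\Big),\qquad U^*:=U_{1,0,I}.
\]

\begin{proposition}\label{Prop:Step}
There are $\theta\in(0,\frac12)$ and $\delta_*>0$ such that the following holds if $\|U_0-\Phi\|_X\le\delta\le\delta_*$. The solution exists on $[0,1-\theta^2]$, and $\|U(t)-U^*(t)\|_X\lesssim\delta$ there. Moreover, there are $\la>0$, $z\in\R^d$ and $R\in SO(d+1)$ with
\[
|\la-\theta|+|z|+|R-I|\lesssim\delta,\qquad\big\|R^{-1}U(1-\theta^2,z+\la\,\cdot\,)-\Phi\big\|_X\le\theta^{2\nu}\delta .
\]
\end{proposition}

\begin{proof}
Fix $\Theta\ge2$ with $4C_0e^{-\omega\Theta}\le e^{-\nu\Theta}$, and put $\theta=e^{-\Theta/2}$. Write $V(\Theta)=\Phi+\psi+\eta$ as in Lemma \ref{Le:Step}. By Theorem \ref{Th:Spectrum},
\[
\psi=s\,y\cdot\nabla\Phi+p\cdot\nabla\Phi+\Omega\Phi,\qquad|s|+|p|+|\Omega|\lesssim\delta .
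\]
Define $[\Gamma g](y):=e^{-\Omega}g(e^{-s}y-p)$. For small $\delta$ we have $\|\Gamma\eta\|_X\le2\|\eta\|_X$. Taylor's formula and \eqref{Symbol} give $\|\Gamma\Phi-\Phi+\psi\|_X+\|\Gamma\psi-\psi\|_X\lesssim\delta^2$. Hence
\[
\|\Gamma V(\Theta)-\Phi\|_X\le2C_0e^{-\omega\Theta}\delta+C\delta^2\le\theta^{2\nu}\delta
\]
if $\delta_*$ is small. This is the claim with $\la=\theta e^{-s}$, $z=-\theta p$ and $R=e^\Omega$.
\end{proof}

\subsection{Proof of Theorem \ref{Th:Stability}}

Assume first that $\delta=\|U_0-\Phi\|_X$, and set $\delta_k=\theta^{2\nu k}\delta$. Starting from $(t_0,\la_0,x_0,R_0)=(0,1,0,I)$, we iterate Proposition \ref{Prop:Step}. We obtain parameters such that
\[
U_k(s,y):=R_k^{-1}U(t_k+\la_k^2s,\ x_k+\la_ky)
\]
satisfies $\|U_k(0)-\Phi\|_X\le\delta_k$ and $\|U_k(s)-U^*(s)\|_X\lesssim\delta_k$ for $0\le s\le1-\theta^2$. They obey
\[
t_{k+1}=t_k+(1-\theta^2)\la_k^2,\qquad\Big|\frac{\la_{k+1}}{\theta\la_k}-1\Big|+\frac{|x_{k+1}-x_k|}{\la_k}+|R_{k+1}-R_k|\lesssim\delta_k .
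\]
Since $\delta_k$ is geometric, $\la_{k+j}=\theta^j\la_k(1+\Oh(\delta_k))$ uniformly in $j\ge0$. Therefore $(t_k,x_k,R_k)$ converges to a limit $(T,x_*,R)$, and
\begin{equation}\label{Param}
\Big|\frac{T-t_k}{\la_k^2}-1\Big|+\frac{|x_*-x_k|}{\la_k}+|R_k^{-1}R-I|\lesssim\delta_k .
\end{equation}
For $k=0$ this is the asserted bound on the parameters.

Let $W=U_{T,x_*,R}$ and $w=U-W$. By \eqref{Param}, the transformation that takes $U$ to $U_k$ takes $W$ to a shrinker whose parameters are within $\Oh(\delta_k)$ of $(1,0,I)$. By \eqref{Symbol}, that shrinker is within $\Oh(\delta_k)$ of $U^*$ in $W^{1,\infty}$ for $0\le s\le1-\theta^2$. On $[t_k,t_{k+1}]$, the quantities $T-t$, $\la_k^2$ and $\theta^{2k}$ are comparable. Scaling back gives
\begin{equation}\label{DecayX}
|w(t,x_*)|+\sqrt{T-t}\,\|\nabla w(t)\|_\infty\lesssim\delta(T-t)^\nu,\qquad0\le t<T .
\end{equation}
In particular, $\sqrt{T-t}\,|\nabla U(t,x_*)|\to|\nabla\Phi(0)|>0$, so $T$ is the blowup time.

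We have $|\nabla W|\lesssim(\sqrt{T-t}+|x-x_*|)^{-1}$. Thus \eqref{DecayX} implies
\begin{equation}\label{Eqw}
(\partial_t-\Delta)w=|\nabla W|^2w+\big(2\nabla W:\nabla w+|\nabla w|^2\big)U=\Oh\big(\delta(T-t)^{\nu-1}\big).
\end{equation}
This bound is integrable in time. By Duhamel's formula, $w(t)$ converges uniformly as $t\to T$, and $|w|\le\|w(0)\|_\infty+C\delta\lesssim\|U_0-\Phi\|_\infty$.

To see that $x_*$ is the only blowup point, suppose that for some $\beta\in(0,\frac12)$ and all $\varrho>0$,
\[
|\nabla U|\lesssim_\varrho(T-t)^{\beta-\frac12}\qquad\text{for }|x-x_*|\ge\varrho .
\]
By \eqref{DecayX} this holds for every $\beta\le\nu$. If $\chi$ is smooth, vanishes near $x_*$ and equals $1$ outside a small ball, then $(\partial_t-\Delta)(\chi U)=\Oh((T-t)^{2\beta-1})$. By Duhamel's formula, the estimate holds with $2\beta$ in place of $\beta$ if $2\beta<\frac12$, and $\nabla(\chi U)$ is bounded if $2\beta>\frac12$. Starting from an irrational $\beta\le\nu$, we reach the second case in finitely many steps.

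Now let $\delta=\|U_0-\Phi\|_\infty$. Lemma \ref{Le:Smoothing} with $\tilde U=U^*$ and $t_1=\frac34$ shows that $U(\frac34,\frac12\,\cdot\,)$ is within $\Oh(\delta)$ of $\Phi$ in $W^{1,\infty}$. We apply the first case to this map and rescale. This gives all claims for $t\ge\frac34$. For $t\le\frac34$ they follow from Lemma \ref{Le:Smoothing} and $\|U^*(t)-W(t)\|_{W^{1,\infty}}\lesssim\delta$. \qed

\section{Existence and uniqueness of the profiles $f_n$}\label{Sec:Existence}

\subsection{Two auxiliary results}

Let $Q$ be the static solution of Eq.~\eqref{Equ} with $Q(0)=0$ and $Q'(0)=1$, extended as an odd function. Its behavior is classical, and we recall the argument.

\begin{lemma}\label{Le:Q}
We have $0<Q<\pi$ on $(0,\infty)$, $Q'$ is bounded, and $Q-\frac\pi2$ changes sign infinitely often. The value $q_*$ of $Q$ at its first critical point lies in $(\frac\pi2,\pi)$.
\end{lemma}

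\begin{proof}
In the variable $\log r$, static solutions satisfy
\begin{equation}\label{Pendulum}
\ddot u+(d-2)\dot u=\tfrac m2\sin(2u),\qquad\big(\dot u^2-m\sin^2u\big)^{\textstyle\cdot}=-2(d-2)\dot u^2 .
\end{equation}
Hence $\dot Q^2<m\sin^2Q$, and by LaSalle's principle the orbit of $Q$ tends to $(\frac\pi2,0)$. This equilibrium is a focus, because $(d-2)^2<4(d-1)$. Finally, $(r^mQ')'>0$ as long as $Q<\frac\pi2$.
\end{proof}

Fix $\bar r$ such that $\frac r2-\frac mr-\frac m{r^2}>1$ for $r\ge\bar r$.

\begin{lemma}\label{Le:Cone}
Let $D$ be a constant multiple of the difference of two solutions of Eq.~\eqref{Eqf}. If $D'(r_1)>D(r_1)\ge0$ for some $r_1\ge\bar r$, then $D'>D>0$ on $(r_1,\infty)$. In particular, $D\to\infty$.
\end{lemma}

\begin{proof}
We have $|L_0D|\le mr^{-2}|D|$. At a first point with $D'=D$ we would have $D>0$ and $(D'-D)'\ge(\frac r2-\frac mr-\frac m{r^2}-1)D>0$, which is impossible.
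\end{proof}

\subsection{Proof of Theorem \ref{Th:Profiles}}

Let $\Sigma$ be the set of $a>0$ for which $f(\cdot\,;a)$ is a profile. Let $Z(a)$ be the number of zeros of $h_a:=f(\cdot\,;a)-\frac\pi2$; all of them are simple. By Lemma \ref{Le:Cone}, $h_a$ has at most one zero in $[\bar r,\infty)$, and none there if $a\in\Sigma$. So $Z(a)$ is finite.

\emph{Step 1: The complement of $\Sigma$ is open, and $Z$ is locally constant on it.} Let $a\notin\Sigma$. By Lemma \ref{Le:Profile}, there is a point $r_1$ at which $H>0$ and $h_ah_a'>0$. These inequalities persist for nearby parameters, and they exclude zeros in $[r_1,\infty)$. The number of zeros in $[0,r_1]$ is locally constant.

\emph{Step 2: Every $a_*\in\Sigma$ is isolated in $\Sigma$. For $a$ near $a_*$, we have $Z(a)=Z(a_*)$ if $a<a_*$, and $Z(a)=Z(a_*)+1$ if $a>a_*$.} Let $f=f(\cdot\,;a_*)$ have order $n$. The function $Y:=\partial_af(\cdot\,;a_*)$ is the regular solution of $A_fY=0$ with $Y'(0)=1$. By Proposition \ref{Prop:Radial} and the facts recalled in Section \ref{Sec:Radial}, $Y$ has exactly $n+1$ zeros in $(0,\infty)$, and $Y\notin L^2_\rho$. So $\tilde Y:=(-1)^{n+1}Y$ is eventually positive and is not $\Oh(e^r)$. Hence $\tilde Y'(r_1)>\tilde Y(r_1)>0$ for some $r_1\ge\bar r$. For $a\ne a_*$ near $a_*$, Lemma \ref{Le:Cone} therefore applies to
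\[
D=(-1)^{n+1}\,\frac{h_a-h_{a_*}}{a-a_*}.
\]
It follows that $a\notin\Sigma$, and that $h_a$ eventually has the sign of $(-1)^{n+1}(a-a_*)$. On the other hand, $h_a$ has $n+1$ zeros in $(0,r_1)$, the sign $(-1)^n$ at $r_1$, and at most one further zero. Thus $Z(a)=n+1$ for $a<a_*$, and $Z(a)=n+2$ for $a>a_*$.

\emph{Step 3: For small $a$ we have $a\notin\Sigma$ and $Z(a)=1$.} The function $Y:=\partial_af(\cdot\,;0)$ solves $(\rho Y')'=m\rho r^{-2}Y$. Hence $Y'>0$, and $Y'\gtrsim1/\rho$ on $[1,\infty)$. So $Y'(r_1)>Y(r_1)>0$ for some $r_1\ge\bar r$. For small $a$, the function $f(\cdot\,;a)$ thus increases on $[0,r_1]$. By Lemma \ref{Le:Cone}, it increases to infinity on $[r_1,\infty)$.

\emph{Step 4: Conclusion.} As $a\to\infty$, we have $f(\cdot/a;a)\to Q$ locally uniformly, so $Z(a)\to\infty$ by Lemma \ref{Le:Q}. The set $\Sigma$ is closed, discrete and bounded away from $0$. The function $Z$ starts at the value $1$, is left-continuous, and changes only by jumping up by one at each point of $\Sigma$. Consequently $\Sigma=\{a_0<a_1<\cdots\}$ with $a_n\to\infty$ and $Z(a_n)=n+1$. The remaining claims follow from Lemma \ref{Le:Profile}(iii) and Proposition \ref{Prop:Radial}. \qed

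\section{Generic blowup}

\subsection{Setup}

Let $u_0\in\Dc$. By uniqueness, the solution starting at $\Phi[u_0]$ is $O(d)$-equivariant. So it equals $\Phi[u(t,\cdot)]$, where $u$ solves Eq.~\eqref{Equ} and is smooth and odd in $r$ for $t>0$. We have $\|u_r\|_\infty\le\|\nabla U\|_\infty\le\sqrt d\,\|u_r\|_\infty$. Comparison with the constants $\pm k\pi$ shows that $u$ is bounded. If $T<\infty$, interior estimates on parabolic cylinders of size comparable to $\min\{r,\sqrt T\}$ give
\begin{equation}\label{Outer}
|u_r(t,r)|\lesssim1+r^{-1},\qquad T/2\le t<T .
\end{equation}
They also show that $u$ extends smoothly to $(0,T]\times(0,\infty)$, with bounded derivatives on $[\frac T2,T]\times[1,\infty)$.

For two solutions $u$ and $\tilde u$, the function $z=(\tilde u-u)/r$ is a radial solution on $\R^{d+2}$ of
\begin{equation}\label{Linear}
z_t=\Delta z+pz,
\end{equation}
where $p=2mr^{-2}\int_0^1\sin^2(u+s(\tilde u-u))\,ds$ is bounded as long as $u_r$ and $\tilde u_r$ are. The same is true of $z=u_t/r$, with $p=2mr^{-2}\sin^2u$. By the strong maximum principle,
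\begin{equation}\label{Order}
u_0\le\tilde u_0,\ u_0\ne\tilde u_0\quad\Longrightarrow\quad u(t,r)<\tilde u(t,r)\ \text{ for }r>0,\qquad u_r(t,0)<\tilde u_r(t,0),
\end{equation}
at all positive times at which both solutions exist.

We shall use three known facts about classical solutions of Eq.~\eqref{Linear} with bounded $p$ on a time interval $[t_1,t_2]$, in any dimension.
\begin{itemize}
\item[(Z)] Let $z$ be a radial solution on a closed ball or annulus, with no zeros on the lateral boundary. Then the number of sign changes of $z(t,\cdot)$ in $r$ is finite for $t>t_1$ and nonincreasing. On a ball, it drops strictly across every $t\in(t_1,t_2)$ with $z(t,0)=0$. See \cite{Ang88}, \cite{CP96}.
\item[(B)] A bounded solution outside a ball that vanishes at $t=t_2$ vanishes identically \cite{ESS03}.
\item[(U)] A solution on a connected domain that vanishes on a nonempty open subdomain for all $t$ vanishes identically \cite{SS87}.
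\end{itemize}

\begin{lemma}\label{Le:Rigid}
Let $u$ and $\tilde u$ solve Eq.~\eqref{Equ} for all $t\in\R$, and be smooth and odd in $r$. If $u_r(t,0)=\tilde u_r(t,0)$ for all $t$, then $u=\tilde u$.
\end{lemma}

\begin{proof}
Suppose that $z=(\tilde u-u)/r$ is nonzero at some $(t_1,r_1)$ with $r_1>0$. Then (Z) applies on the ball of radius $r_1$ for $t$ near $t_1$. Since $z(t,0)=0$ for all $t$, a finite number of sign changes would drop infinitely often.
\end{proof}

\subsection{Exclusion of type II blowup}

In this subsection, $u_0\in\Bc$.

\begin{lemma}\label{Le:Zeros}
There are $r_0>0$ and $t_*<T$ such that, on $[t_*,T)$, the function $u_r(t,0)$ is monotone and the number of sign changes of $u(t,\cdot)\pm\frac\pi2$ in $(0,r_0)$ is bounded.
\end{lemma}

\begin{proof}
Suppose that $u_t(T,r)=0$ for all $r\ge1$. Then (B) and (U), applied to $u_t/r$, show that $u$ is static on $(\frac T2,T)$. This contradicts blowup. So $u_t(T,\cdot)\ne0$ on some interval. By Eq.~\eqref{Equ}, $\cos u(T,\cdot)$ cannot vanish on all of that interval. We thus find $r_0$ such that $u_t(t,r_0)\ne0$ and $\cos u(t,r_0)\ne0$ for all $t$ near $T$.

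Apply (Z) to $u_t/r$ on the ball of radius $r_0$. It shows that $u_{tr}(t,0)$ vanishes only finitely often near $T$, which gives the first claim. The functions $u\pm\frac\pi2$ solve equations of the form \eqref{Linear} in $\R^d\setminus\{0\}$ with $|p|\le mr^{-2}$. On each compact time interval before $T$, they have no zeros for small $r$. So (Z) on annuli gives the second claim.
\end{proof}

\begin{proposition}\label{Prop:TypeI}
The function $M(t):=\|u_r(t,\cdot)\|_\infty$ satisfies $M(t)\lesssim(T-t)^{-1/2}$.
\end{proposition}

\begin{proof}
The function $M$ is continuous on $(0,T)$, and $M(t)\to\infty$ by \eqref{Lower}. For large $k$, let $t_k$ be the first time at which $M=2^k$. If $4^k(t_{k+1}-t_k)$ is bounded, then $T-t_k\lesssim4^{-k}$, and the claim follows.

Otherwise $4^k(t_{k+1}-t_k)\to\infty$ along a subsequence. The solutions
\[
u^k(s,r):=u(t_k+4^{-k}s,2^{-k}r)
\]
are then uniformly bounded and satisfy $|u^k_r|\le2$ on time intervals that exhaust $\R$. A further subsequence converges in $C^\infty_{\mathrm{loc}}(\R\times[0,\infty))$ to a solution $\bar u$ with $|\bar u_r|\le2$. We have $\|u^k_r(0,\cdot)\|_\infty=1$, while $|u^k_r(0,r)|\lesssim2^{-k}+r^{-1}$ by \eqref{Outer}. Hence $\bar u\ne0$.

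The bounded function $\bar u_r(s,0)$ is monotone by Lemma \ref{Le:Zeros}, and not identically zero by Lemma \ref{Le:Rigid}. So it has a limit $\beta\ne0$ as $s\to\infty$ or as $s\to-\infty$. A sequence of time translates of $\bar u$ therefore converges to a solution whose slope at $r=0$ equals $\beta$ at all times. By Lemma \ref{Le:Rigid}, this solution is $Q(\beta r)$.

A diagonal argument now gives $s_j\to T$ and $\mu_j\to0$ such that $u(s_j,\mu_jr)\to Q(\beta r)$ locally uniformly. By Lemma \ref{Le:Q}, the number of sign changes of $u(s_j,\cdot)-\frac\pi2\operatorname{sgn}\beta$ in $(0,r_0)$ tends to infinity. This contradicts Lemma \ref{Le:Zeros}.
\end{proof}

\subsection{Proof of Theorem \ref{Th:Generic}}

(i) Let $v(\tau,r):=u(T-e^{-\tau},e^{-\tau/2}r)$. Then $V=\Phi[v]$ solves Eq.~\eqref{EqV}. By Proposition \ref{Prop:TypeI}, all its spatial derivatives are bounded uniformly for large $\tau$. Integration by parts gives Struwe's monotonicity formula \cite{Str88},
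\[
\frac{d}{d\tau}\int|\nabla V|^2\sigma\,dy=-2\int|\partial_\tau V|^2\sigma\,dy .
\]
Hence every sequence $v(\tau_j+\cdot,\cdot)$ with $\tau_j\to\infty$ has a subsequence that converges in $C^\infty_{\mathrm{loc}}$ to a bounded regular solution of Eq.~\eqref{Eqf}. By Theorem \ref{Th:Profiles}, the limit is $0$ or one of the $\pm f_n$. The bounded continuous function $v_r(\tau,0)$ thus has all its limit points in the discrete set $\{0,\pm a_0,\pm a_1,\dots\}$, so it converges. Consequently $v(\tau,\cdot)$ has a single limit $f$ in $C^1_{\mathrm{loc}}$. By \eqref{Outer}, $|v_r|\lesssim e^{-\tau/2}+r^{-1}$, and therefore $\|v_r(\tau,\cdot)-f'\|_\infty\to0$. Finally, $f\ne0$ by \eqref{Lower}.

\smallskip
(ii) By the symmetry $u\mapsto-u$, it suffices to cover each $\Bc_n^+$, $n\ge1$, by countably many sets none of which contains two distinct comparable elements. Write $f=f_n$. Since $f'$ changes sign, there are $r_1>0$ and $\mu>1$ with
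\[
3\kappa:=f(r_1)-f(\mu r_1)>0 .
\]
For positive rationals $q$ and $\ell$, let $\mathcal E_{q,\ell}$ be the set of $u_0\in\Bc_n^+$ such that $\ell\le T-q<\mu^2\ell$ and
\[
|u(t,\sqrt{T-t}\,r)-f(r)|\le\kappa\qquad\text{for }q\le t<T,\ r\in\{r_1,\mu r_1\}.
\]
These sets cover $\Bc_n^+$. Suppose that $u_0\le\tilde u_0$ are distinct elements of $\mathcal E_{q,\ell}$, with blowup times $T$ and $\tilde T$. Since $u_r(t,0)\to+\infty$ as $t\to T$, \eqref{Order} forces $\tilde T\le T$.

If $\tilde T<T$, then $(T-t)/(\tilde T-t)$ is less than $\mu^2$ at $t=q$ and tends to infinity as $t\to\tilde T$. So it equals $\mu^2$ at some $t\in(q,\tilde T)$. At $r=r_1\sqrt{T-t}=\mu r_1(\tilde T-t)^{1/2}$ we get
\[
f(r_1)-\kappa\le u(t,r)\le\tilde u(t,r)\le f(\mu r_1)+\kappa,
\]
which contradicts the definition of $\kappa$.

If $\tilde T=T$, then $z:=\tilde v-v$ is positive for $r>0$. With $v^s:=v+sz$, it solves
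\[
z_\tau=-A_fz+pz,\qquad p=\frac m{r^2}\int_0^1\big(\cos2f-\cos2v^s\big)\,ds .
\]
Since $|\cos2f-\cos2v^s|\le2|v^s-f|\,|v^s+f|$, \eqref{Conv} gives $\|p(\tau)\|_\infty\to0$. Let $\varphi>0$ be the first eigenfunction of $A_f$; its eigenvalue is at most $-1$. Then $I(\tau):=\int_0^\infty z\varphi\rho\,dr$ is positive and satisfies $I'\ge\frac12I$ for large $\tau$. But $I\to0$ by \eqref{Conv}, a contradiction.

\smallskip
(iii) Let $u_0\in\Bc_n^+$ and $s>0$. By \eqref{Order}, the solution starting at $u_0+sh$ blows up no later than $u$. These data are totally ordered, so by (ii) all but countably many lie in $\Bc_0$.

For openness, let $u_0\in\Bc_0^+$, and take $\eps$ from Theorem \ref{Th:Stability}. By \eqref{Conv} and \eqref{CorotX}, there is $t_1\in(0,T)$ with
\[
\|U(t_1,\sqrt{T-t_1}\,\cdot\,)-\Phi\|_X<\eps .
\]
By Lemma \ref{Le:Smoothing}, this inequality persists, with the same $t_1$ and $T$, for the solution $\tilde U$ generated by any $\tilde u_0\in\Dc$ uniformly close to $u_0$. So Theorem \ref{Th:Stability} applies to a rescaling of $\tilde U$. Hence $\tilde u_0\in\Bc$, the blowup point is $0$ by \eqref{Outer}, and $(\tilde T-t)^{1/2}|\tilde u_r(t,0)|\to a_0$. As the $a_n$ are distinct, $\tilde u_0\in\Bc_0$. The case of the negative sign is symmetric. \qed

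\section{Continuation beyond blowup}

In this section, a \emph{solution on $[0,t_0]$} is a bounded solution of Eq.~\eqref{Equ} that is smooth on $[0,t_0]\times(0,\infty)$. We write $\Delta=\partial_r^2+\frac mr\partial_r$.

\subsection{Trapping in a hemisphere}

The key fact is that $f_0$ overshoots the equator by more than $Q$ does.

\begin{lemma}\label{Le:Overshoot}
We have $q_*<b<\pi$.
\end{lemma}

\begin{proof}
Lemma \ref{Le:Profile} gives $b<\pi$. Regard $p_1=rf_0'$ as a function of $u=f_0(r)\in(0,b)$. Up to the first critical point of $Q$, regard $p_2=rQ'$ as a function of $u=Q(r)\in(0,q_*)$. Both are positive and tend to zero at the endpoints. The equations for $f_0$ and $Q$ become
\[
\frac{d}{du}p_1^2=m\sin2u-2(d-2)p_1+r^2p_1,\qquad\frac{d}{du}p_2^2=m\sin2u-2(d-2)p_2 .
\]
Thus $g:=p_1^2-p_2^2$ satisfies $g(0^+)=0$, and $g'>0$ wherever $g\le0$. It follows that $g>0$ on $(0,\min\{b,q_*\})$.

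If $b<q_*$, then $g(b^-)=-p_2(b)^2<0$, which is impossible. Let $b=q_*$. Then $g(b^-)=0$. Moreover $\frac d{du}p_1^2=2r(rf_0')'\to0$ as $u\to b$, so $g'(b^-)=-m\sin2q_*>0$. Hence $g<0$ just below $b$, which is again impossible.
\end{proof}

\begin{lemma}\label{Le:Trap}
Let $u$ be a solution on $[0,t_0]$, let $c\in(q_*,\pi)$, and let $r_0\in(0,\infty]$. Assume that $c\le u\le\pi$ on $\{0\}\times(0,r_0)$ and, if $r_0<\infty$, on $[0,t_0]\times\{r_0\}$. Then
\begin{equation}\label{Trapped}
c\le u\le\pi\qquad\text{on }[0,t_0]\times(0,r_0).
\end{equation}
\end{lemma}

\begin{proof}
Let $S$ be the static solution with $S(1)=c$ and $S'(1)=0$. We follow its orbit under \eqref{Pendulum} backwards. Since $\sin2u<0$ on $[q_*,c]$, the orbit enters $\{\dot u>0\}$ and cannot return to the segment $[q_*,c]\times\{0\}$. It cannot meet the arc of the orbit of $Q$ from $(0,0)$ to $(q_*,0)$. Nor can it converge to the saddle $(0,0)$ from $\{u>0\}$, because that branch of the unstable manifold is the orbit of $Q$. So it reaches $u=0$ with $\dot u>0$. From there on, $\dot u^2-m\sin^2u$ is positive and increases backwards. Hence $S$ is increasing on $(0,1]$, and $S(0^+)=-\infty$.

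Extend $S$ by the constant $c$ for $r\ge1$. Since $\sin2c<0$, each $S(r/\eps)$ is a subsolution of Eq.~\eqref{Equ} of class $C^{1,1}_{\mathrm{loc}}$. It is at most $c$, and it lies below $\inf u$ for small $r$. The comparison principle, which is now needed only away from $r=0$, gives $u\ge S(r/\eps)$ on $[0,t_0]\times(0,r_0)$. Letting $\eps\to0$, we get $u\ge c$. The same argument for the solution $2\pi-u$ gives $2\pi-u\ge c'$ for every $c'\in(q_*,\pi)$. Thus $u\le\pi$.
\end{proof}

\subsection{Uniqueness and regularity of trapped solutions}

\begin{lemma}\label{Le:Unique}
Let $c\in(\frac\pi2,\pi)$ and $0<r_0<\infty$. A solution on $[0,t_0]$ that satisfies \eqref{Trapped} is uniquely determined by $u(0,\cdot)$. The map $\Phi[u]$ is smooth on $(0,t_0)\times\R^d$, and $0\le\pi-u\lesssim(r/\sqrt t)^\beta$ for some $\beta>0$ and all $r<r_0$.
\end{lemma}

\begin{proof}
Let $u$ and $\tilde u$ be two such solutions with the same data. Then $z=\pi-u$ and $\tilde z=\pi-\tilde u$ solve Eq.~\eqref{Equ}, and take values in $[0,\pi-c]$ for $r<r_0$. Their difference $D$ satisfies
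\begin{equation}\label{EqD}
D_t=\Delta D+\frac{mp}{r^2}D,\qquad p=-\cos(z+\tilde z)\frac{\sin D}{D}.
\end{equation}
Put $\kappa=\cos^2c$ and $g=\frac12(\sin^2z+\sin^2\tilde z)\in[0,1]$. For $r<r_0$ we have $-\cos(z+\tilde z)\le g-\kappa$, and so $p\le(1-\kappa)g$. In the same region,
\[
(\partial_t-\Delta)\cos z=\Big(z_r^2+\frac{m\sin^2z}{r^2}\Big)\cos z,\qquad-\Delta\frac1r\ge0,
\]
and likewise for $\tilde z$. Weighted geometric means are concave. Hence $\Psi:=(\cos z\cos\tilde z)^{(1-\kappa)/2}r^{-\kappa}$ satisfies
\[
(\partial_t-\Delta)\Psi\ge\frac{m(1-\kappa)g}{r^2}\Psi\ge\frac{mp}{r^2}\Psi,\qquad r<r_0 .
\]
Modify $\Psi$ for $r\ge r_0/2$ to a smooth positive function that equals $r$ for $r\ge r_0$. For large $K$, the function $e^{Kt}\Psi$ is a supersolution of Eq.~\eqref{EqD} on $[0,t_0]\times(0,\infty)$. It tends to infinity as $r\to0$ and as $r\to\infty$. Since $D$ is bounded, the maximum principle gives $|D|\le\eps e^{Kt}\Psi$ for every $\eps>0$. So $D=0$.

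For regularity, let $\beta\in(0,1)$, and suppose that $\frac m2\sin2z\ge\beta(\beta+d-2)z$ on $[t_1,t_0]\times(0,r_1)$, where $r_1\le r_0$. Then $z$ is a subsolution there for the operator $\partial_t-\Delta+\beta(\beta+d-2)r^{-2}$. A direct computation shows that $1/r$ and $r^\beta(r^2+t-t_1)^{-\beta/2}$ are supersolutions. We compare $z$ with $Cr^\beta(r^2+t-t_1)^{-\beta/2}+\eps/r$ and let $\eps\to0$. This gives
\[
z\lesssim r^\beta(r^2+t-t_1)^{-\beta/2}\qquad\text{on }[t_1,t_0]\times(0,r_1).
\]
By \eqref{Trapped}, the hypothesis holds with $t_1=0$, $r_1=r_0$ and a small $\beta$. By the resulting bound, it then holds for any $t_1>0$ and any $\beta<1$, provided $r_1$ is small. Interior estimates give $|z_r|\lesssim r^{\beta-1}$ for small $r$, locally uniformly in $t>0$. Hence $|\nabla\Phi[u]|$ is locally integrable to every finite power on $(0,t_0)\times\R^d$, and $\Phi[u]$ solves Eq.~\eqref{Flow} there in the sense of distributions. Parabolic $L^p$ and Schauder estimates show that it is smooth.
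\end{proof}

\subsection{Proof of Theorem \ref{Th:Continuation}}

Let $u_0\in\Bc_0^+$; an example is $u_0=f_0$. As in the proof of Theorem \ref{Th:Generic}(iii), Theorem \ref{Th:Stability} applies to a rescaling of $U$. We have $x_*=0$, and $R=I$ by \eqref{Conv}. The remainder $w$ is continuous up to $t=T$, and $w(T,0)=0$. So the distance from $u(t,r)-f_0(r/\sqrt{T-t})$ to $2\pi\mathbb Z$ tends to zero as $(t,r)\to(T,0)$. This function is continuous and vanishes at $r=0$, so it tends to zero itself. In particular, $u(T,r)\to b$ as $r\to0$.

To construct a continuation, solve Eq.~\eqref{Equ} for $t>T$ and $r>1/j$, with initial value $u(T,\cdot)$ and constant boundary value $u(T,1/j)$. These solutions are global, and they are uniformly bounded by comparison with multiples of $\pi$. Each extends $u$ as a solution across $t=T$. By interior estimates, a subsequence converges as $j\to\infty$ to a continuation.

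By Lemma \ref{Le:Overshoot}, we can fix $c\in(q_*,b)$ and $r_0>0$ such that $c<u(T,\cdot)<\pi$ on $(0,r_0]$. Any two continuations satisfy these inequalities at $r=r_0$ on a common interval $[T,T+t_0]$. By Lemmas \ref{Le:Trap} and \ref{Le:Unique}, they agree on this interval. They define a smooth map for $T<t<T+t_0$, and
\begin{equation}\label{Origin}
0\le\pi-u(t,r)\lesssim\big(r/\sqrt{t-T}\big)^\beta,\qquad r<r_0 .
\end{equation}

Finally, consider $u(T+\la^2t,\la r)$ as $\la\to0$. By interior estimates, every sequence has a subsequence that converges in $C^\infty_{\mathrm{loc}}(\R\times(0,\infty))$. The limit is a bounded solution that equals $b$ at $t=0$. By Lemma \ref{Le:Trap} with $c=b$ and $r_0=\infty$, and by Lemma \ref{Le:Unique}, there is only one bounded solution for $t\ge0$ with this initial value. Hence the whole family converges for $t\ge0$, and the limit is scale-invariant. We write it as $\pi-F(r/\sqrt t)$. Then $F(\infty)=\pi-b$, and by Lemma \ref{Le:Unique}, $F$ is smooth on $[0,\infty)$ with $F(0)=0$. By \eqref{Origin}, the convergence at $t=1$ is locally uniform up to $r=0$.

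If $\tilde F$ is another function as in the theorem, then $\pi-\tilde F(r/\sqrt t)$ is a bounded solution with the initial value $b$. It is smooth up to $t=0$ for $r>0$, by parabolic regularity. So $\tilde F=F$. \qed

\appendix

\section{Proof of Lemma \ref{Le:Smoothing}}\label{App}

We work on the part of $[0,t_1]$ where $U$ exists, and put $w=U-\tilde U$. Since $w\cdot U=-w\cdot\tilde U=\frac12|w|^2$,
\[
(\partial_t-\Delta)|w|^2=-2|\nabla w|^2+\big(|\nabla U|^2+|\nabla\tilde U|^2\big)|w|^2\le-2\big(1-|w|^2\big)|\nabla w|^2+3K^2|w|^2 .
\]
As long as $\|w\|_\infty\le1$, the maximum principle gives $\|w(t)\|_\infty^2\le e^{3K^2t}\delta^2$. For small $\delta$, this bound therefore holds throughout.

The function $M(t):=\sup_{0<s\le t}\sqrt s\,\|\nabla w(s)\|_\infty$ is continuous. It tends to $0$ as $t\to0$, because $U_0$ is Lipschitz. As in \eqref{Eqw},
\[
|(\partial_t-\Delta)w|\le|\nabla w|^2+2K|\nabla w|+K^2|w| .
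\]
For $0<\kappa\le\frac12$, Duhamel's formula on the intervals $[(1-\kappa)s,s]$ yields
\[
M(t)\le C\kappa^{-1/2}\delta+C\kappa^{1/2}\big(M(t)+M(t)^2\big),
\]
where $C$ depends only on $d$, $K$ and $t_1$. Choose $\kappa$ with $C\kappa^{1/2}\le\frac14$. Then $M(t)\le1$ implies $M(t)\le2C\kappa^{-1/2}\delta$. By continuity, $M(t)\lesssim\delta$ throughout if $\delta$ is small. By \eqref{Lower}, $U$ exists on all of $[0,t_1]$. \qed

\end{document}
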